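# Weak solutions of the flame propagation problem for arbitrary initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat equation with the condition $|Du|=1$ on the free boundary, a model for premixed flames. In 1995 Caffarelli and Vázquez constructed distributional solutions for a class of data that make the solution decrease in time. We construct one for every nonnegative, compactly supported Lipschitz datum, in every dimension. The main tool is a comparison principle for distributional subsolutions, proved with a space-time regularization of Kim and Požár. Along any strictly increasing family of data, with countably many exceptions, the solution is unique and the high activation energy approximation converges to it. We also prove existence for the two-phase problem.

## 1. Introduction

Let $n\ge1$ and $Q=\mathbb R^n\times(0,\infty)$. Given a nonnegative Lipschitz function $u_0$ with compact support, we look for $u\ge0$ such that

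$$
\begin{cases}
u_t=\Delta u&\text{in }\{u>0\},\\
|Du|=1&\text{on }\partial\{u>0\},\\
u(\cdot,0)=u_0&\text{on }\mathbb R^n.
\end{cases}\tag{1.1}
$$

In combustion theory, (1.1) arises as the high activation energy limit $\varepsilon\to0$ of

$$
u^\varepsilon_t=\Delta u^\varepsilon-\beta_\varepsilon(u^\varepsilon),\qquad \beta_\varepsilon(s)=\varepsilon^{-1}\beta(s/\varepsilon),\tag{1.2}
$$

with $\beta$ as in Section 1.1. Fronts collide and holes close, so classical solutions cannot be expected for all time. Integration by parts leads to the weak formulation

$$
\iint_Q u\,(\phi_t+\Delta\phi)\,dx\,dt=\int_0^\infty\!\!\int_{\partial^*\{u(\cdot,t)>0\}}\phi\,d\mathcal H^{n-1}dt,\qquad\phi\in C_c^\infty(Q),\tag{1.3}
$$

where $\partial^*$ is the reduced boundary. Our goal is to solve (1.3) for all data. To our knowledge, this has been open since the work of Caffarelli and Vázquez [CV1].

The difficulty is that a limit of (1.2) can lose heat on surfaces that have the positive phase on both sides. The right-hand side of (1.3) does not see such surfaces (Example 1.2). We show that the *largest* solution loses no heat in this way. It is the limit of solutions that are strictly positive on its support. These are caloric across every hidden surface, so heat can leave only through the reduced boundary.

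The strict separation comes from the method that Kim and Požár [KP] developed for elliptic-parabolic phase transitions. As in their problem, the boundary condition in (1.1) prescribes no velocity, so two free boundaries might first touch at infinite speed. Their idea is to take a sup-convolution over a space-time set whose top is flatter than a paraboloid, which makes such a contact impossible.

### Literature review

Caffarelli and Vázquez [CV1] proved uniform estimates for (1.2) and introduced the weak formulation, for Lipschitz free boundaries. They verified it for data that are strictly superharmonic in their positivity set and satisfy a compatibility condition. The reduced boundary form (1.3) is the parabolic version of the formulation of Alt and Caffarelli [AC]. Existence or uniqueness under geometric hypotheses is proved in [GHV, LVW, P], among others. Limits of (1.2) are not unique in general [PY].

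For general data, the closest result is that of Weiss [W]. He showed that every limit $u$ of (1.2), paired with a characteristic function $\chi\ge\chi_{\{u>0\}}$, is a solution in the sense of domain variations. His representation of $\Delta u-u_t$ contains, besides a surface measure of density one, a term on two-sided boundaries and a term on a degenerate set. Andersson and Weiss [AW] proved that flat free boundaries of such solutions are regular. In the stationary case, Kriventsov and Weiss [KW] obtained rectifiability and identified $\chi$, using the frequency formula of Varvaruca and Weiss [VW].

Kim [K] introduced viscosity solutions of (1.1) and proved comparison for strictly separated data, using convolutions that go back to [CV2]. That theory does not provide (1.3). For the two-phase problem, Caffarelli, Lederman and Wolanski [CLW1, CLW2] proved uniform estimates and obtained the jump condition in pointwise and viscosity senses, under assumptions on the limit.

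### Summary of the main results

The notions of solution are defined in Section 2. A *weak solution* satisfies (1.3), a local energy inequality, and a gradient bound at the free boundary. We write $f\prec g$ if $f<g$ on $\operatorname{supp}f$.

**Theorem 1** (Theorem 3.1). *Let $u$ be a subsolution and $v$ a supersolution of (1.1). If $u(\cdot,0)\prec v(\cdot,0)$, then $u\prec v$.*

The main result is the following.

**Theorem 2** (Theorem 4.1). *For every nonnegative Lipschitz $u_0$ with compact support, (1.1) has a global weak solution $\overline u$. It is the largest subsolution with datum $u_0$. For every $\beta$, it is a limit of solutions of (1.2) with suitable data converging to $u_0$.*

**Theorem 3** (Theorem 5.1). *Let $u_0^\lambda$ be data with $u_0^\lambda\prec u_0^{\lambda'}$ for $\lambda<\lambda'$. For all but countably many $\lambda$, the weak solution with datum $u_0^\lambda$ is unique. For these $\lambda$ and every $\beta$, the solutions of (1.2) with datum $u_0^\lambda$ converge to it as $\varepsilon\to0$.*

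**Theorem 4** (Theorem 6.3). *For every compactly supported Lipschitz datum of any sign, the two-phase problem, with the condition $|Du^+|^2-|Du^-|^2=1$, has a global distributional solution.*

**Remark 1.1.** We do not claim that the free boundary is Lipschitz. In view of [PY], uniqueness cannot be expected for all data. For the two-phase problem we prove existence only.

**Example 1.2** (Hidden boundary). Let $0<\theta<1$. The even, nonconstant solution of $w''=\beta_\varepsilon(w)$ with slopes $\pm\theta$ at infinity converges to $\theta|x|$. For $u=\theta|x_1|$, the left-hand side of (1.3) is $2\theta\int\!\!\int_{\{x_1=0\}}\phi$, while the right-hand side is zero. So (1.3) cannot follow from local properties shared by all limits of (1.2).

### 1.1. Assumptions on the reaction term and the data

The function $\beta$ is Lipschitz on $\mathbb R$, positive on $(0,1)$, zero elsewhere, and $\int\beta=1/2$. We put $b(s)=2\int_0^s\beta$. Solutions of (1.2) are understood to be bounded.

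A *datum* is a Lipschitz function with compact support. Data are nonnegative except in Section 6 and the Appendix. We write $u_0^j\Rightarrow u_0$ if the following three conditions hold:

- $u_0^j\to u_0$ uniformly;
- the Lipschitz constants of $u_0^j$ are bounded;
- every neighborhood of $\operatorname{supp}u_0$ contains $\operatorname{supp}u_0^j$ for large $j$.

### 1.2. Notation

- $D$, $\operatorname{div}$ and $\Delta$ act on the space variables.
- For $P=(x,t)$, let $Q_\rho(P)=B_\rho(x)\times(t-\rho^2,t)$.
- $G(x,\tau)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$ is the heat kernel.
- For a function $u$ we set $\chi_u=\chi_{\{u>0\}}$, $\mu_u=\Delta u-u_t$, $e_u=|Du|^2+\chi_u$ and $u^\pm=\max(\pm u,0)$. Its support is taken in $\overline Q$.
- For $p\in\mathbb R^n$, let $T(p)=2p\otimes p-|p|^2\mathrm{Id}$.

## 2. Weak solutions

**Definition 2.1.** A continuous function $u\ge0$ on $\overline Q$ is *admissible* if it is Lipschitz in $x$ uniformly in $t$, it is caloric in $Q\cap\{u>0\}$, and $\operatorname{supp}u\cap\{t\le t_1\}$ is compact for every $t_1$.

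An admissible function is subcaloric, so $\mu_u$ is a nonnegative Radon measure on $Q$. By Lemma A.1,

$$
|u(x,t)-u(y,s)|\le C_n\|Du\|_\infty\big(|x-y|+|t-s|^{1/2}\big).\tag{2.1}
$$

**Definition 2.2.** An admissible $u$ is a *subsolution* if $u_t\in L^2_{\rm loc}(Q)$ and

- **(S1)** $D\chi_u$ is a Radon measure on $Q$, and $|D\chi_u|\le\mu_u$;
- **(S2)** $\partial_te_u\le2\operatorname{div}(u_tDu)-2u_t^2$ in $\mathcal D'(Q)$;
- **(S3)** $\operatorname{supp}u\cap\{t=0\}=\operatorname{supp}u(\cdot,0)\times\{0\}$.

An admissible $u$ is a *supersolution* if

- **(S4)** $\displaystyle\limsup_{\{u>0\}\ni P'\to P}|Du(P')|\le1$ at every $P\in Q\cap\partial\{u>0\}$.

A *relaxed solution* is both a subsolution and a supersolution. A *weak solution* is a relaxed solution with $\mu_u=|D\chi_u|$.

**Remark 2.3.** By slicing and De Giorgi's structure theorem [AFP, Chapter 3], $|D\chi_u|$ is the measure $\mathcal H^{n-1}\llcorner\partial^*\{u(\cdot,t)>0\}\,dt$. Hence weak solutions satisfy (1.3). Smooth classical solutions satisfy (S1)–(S4), with equality in (S1) and (S2).

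**Definition 2.4.** A *singular limit* with datum $u_0$ is a locally uniform limit on $\overline Q$ of solutions of (1.2) with $\varepsilon=\varepsilon_j\to0$ and data $u_0^j\Rightarrow u_0$.

The next proposition is proved in Section 6, independently of Sections 3–5.

**Proposition 2.5.** *Let $\varepsilon_j\to0$ and $u_0^j\Rightarrow u_0$, where the $u_0^j$ are nonnegative and $L$-Lipschitz. Then a subsequence of the solutions of (1.2) converges locally uniformly on $\overline Q$. Every limit $u$ is a relaxed solution with datum $u_0$, and*

$$
|Du|^2\le1+L\min\big(L,\,u/\sqrt t\big)\quad\text{in }Q\cap\{u>0\},\qquad \|u_t\|_{L^2(Q')}\le C(L,Q')\quad\text{for }Q'\Subset Q.\tag{2.2}
$$

## 3. Comparison principle

**Theorem 3.1.** *Let $u$ be a subsolution and $v$ a supersolution, with $u(\cdot,0)\prec v(\cdot,0)$. Then $u\prec v$.*

### Heuristic arguments

The maximum principle keeps $(1+\eta)u$ below $v$ until the support of $u$ first meets $\{v=0\}$. If both free boundaries were smooth there, the slope of $(1+\eta)u$ would be at least $1+\eta$, and that of $v$ at most $1$. This is impossible.

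To make this rigorous we thicken the support of $u$ by the flattened set of [KP]. At the first contact, $u$ vanishes in one translate of this set and $v$ is positive in part of another. We exclude contact at the two poles, where the speed would be infinite. At any other contact point we can compare slopes. Since $u$ satisfies only integral inequalities, the barrier arguments for the subsolution in [K, KP] are replaced by the two lemmas below.

### 3.1. Properties of subsolutions

**Lemma 3.2** (Density). *Let $u$ be a subsolution with $|Du|\le L$. There is $\eta_0=\eta_0(n,L)>0$ such that, if $P=(x_0,t_0)\in\operatorname{supp}u$, $u(P)=0$ and $\rho^2<t_0$, then*
$$|\{u>0\}\cap Q_\rho(P)|\ge\eta_0\rho^{n+2}.$$

*Proof.* After a translation and the scaling $u\mapsto\rho^{-1}u(\rho x,\rho^2t)$, we may take $P=0$ and $\rho=1$. Write $\chi=\chi_u$. By (2.1), $u+e_u\le C\chi$ a.e. in $B_1\times(-1,1)$.

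Suppose that the estimate fails with some $\eta_0<1$. Put
$$r_j=\tfrac12+2^{-j-1},\qquad C_j=B_{r_j}\times(-r_j^2,\eta_0),\qquad m_j=\iint_{C_j}\chi .$$
Then $m_0\le C\eta_0$. Let $\phi$ be a cutoff that equals $1$ on $C_{j+1}$, vanishes near the parabolic boundary of $C_j$, and satisfies $|D\phi|^2+|D^2\phi|+|\phi_t|\le C4^j$.

Test (S2) with $\phi^2$ up to time $t$, and use $-4u_t\phi\, Du\cdot D\phi\le2u_t^2\phi^2+2|Du|^2|D\phi|^2$. For a.e. $t<\eta_0$ this gives
$$\int\chi\phi^2\,dx\le\iint_{C_j}\big(e_u|\partial_t\phi^2|+2|Du|^2|D\phi|^2\big)\le C4^jm_j .$$
Next, test (S1) with $\phi^2$ up to time $\eta_0$. The terminal term has a favorable sign, so
$$\int_{C_j}\phi^2\,d|D\chi|\le\iint_{C_j}u\,(\Delta+\partial_t)\phi^2\le C4^jm_j .$$
Hence $\int_{C_j}|D(\chi\phi^2)|\le C4^jm_j$.

For $t\in(-r_{j+1}^2,\eta_0)$ let $a(t)=\int_{B_{r_{j+1}}}\chi\,dx$. The Sobolev inequality on time slices gives $a(t)\le Ca(t)^{1/n}\int|D(\chi\phi^2)(\cdot,t)|$. Integrating in time,
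$$m_{j+1}\le C\,(4^jm_j)^{1+1/n},$$
with $C=C(n,L)$. If $\eta_0$ is small, this recursion forces $m_j\to0$. Then $u=0$ in $B_{1/2}\times(-1/4,\eta_0)$, which contradicts $0\in\operatorname{supp}u$. ∎

**Lemma 3.3** (Slope). *Let $u$ be a subsolution and $P\in Q\cap\operatorname{supp}u$, with $u(P)=0$. Put $u_\rho(y,s)=\rho^{-1}u(P+(\rho y,\rho^2s))$. Suppose that for some unit vector $\nu$ and some $\alpha\ge0$:*

1. *on each compact subset of $\{y\cdot\nu<0\}$, $u_\rho$ vanishes for all small $\rho$;*
2. *$\limsup_{\rho\to0}u_\rho(y,s)\le\alpha\,(y\cdot\nu)^+$ for all $(y,s)$.*

*Then $\alpha\ge1$.*

*Proof.* Take $\nu=e_n$. By (2.1), the family $u_\rho$ is precompact in $C_{\rm loc}(\mathbb R^{n+1})$. Each limit $U$ as $\rho\to0$ is subcaloric, is Lipschitz in $y$, and satisfies $0\le U\le\alpha y_n^+$.

**Step 1.** Some limit is linear in $\{y_n>0,\ s<0\}$.

The function $\Psi(y,s)=-2\,\partial_nG(y,-s)$ solves the backward heat equation and has the sign of $y_n$. For a limit $U$, set $m_U(\tau)=\int(U\Psi)(y,-\tau)\,dy$. This quantity is bounded and nonnegative, and it is invariant under the scaling. Since $\mu_U$ is supported in $\{y_n\ge0\}$,
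$$m_U(\tau_2)-m_U(\tau_1)=\int_{\{-\tau_2<s<-\tau_1\}}\Psi\,d\mu_U\ge0\qquad(0<\tau_1<\tau_2).$$
So $m_U(0+)$ exists, and $m$ is constant for any blow-up of $U$ at the origin. By a diagonal argument, such a blow-up is itself a limit of the $u_\rho$.

We may therefore choose $U=\lim u_{\rho_j}$ with $\mu_U=0$ in $\{y_n>0,\ s<0\}$. The odd reflection of $U|_{\{y_n>0\}}$ is then an ancient caloric function with bounded gradient. Liouville's theorem gives $U=\alpha'y_n^+$ for $s<0$, where $0\le\alpha'\le\alpha$.

**Step 2.** Along a subsequence, $\chi_{u_{\rho_j}}$ converges weakly-$*$ to some $\chi_\infty$. We have $\chi_\infty=0$ on $\{y_n<0\}$ by hypothesis 1, and $\chi_\infty=1$ on $\{U>0\}$. Condition (S1) is scale invariant and passes to weak limits, so
$$|D\chi_\infty|\le\mu_U=\alpha'\,\mathcal H^{n-1}\llcorner\{y_n=0\}\,ds\qquad\text{in }\{s<0\}.$$
If $\alpha'=0$, then $\chi_\infty=0$ for $s<0$, contrary to Lemma 3.2. Thus $\alpha'>0$ and $\chi_\infty=\chi_{\{y_n>0\}}$ for $s<0$. The inequality now gives $\alpha'\ge1$. ∎

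### 3.2. Regularization and the first contact

For the rest of this section, $u$ and $v$ are as in Theorem 3.1. Following [KP], let
$$E=\{(x,t):|x|^3+t^2\le r^2\}.$$
For $t\ge r$, define
$$Z(P)=\max_{P+E}u,\qquad A=(\operatorname{supp}u+E)\cap\{t\ge r\}.$$
By (S3), compactness and continuity, we can fix $\eta,r>0$ so small that

$$
(1+\eta)u(P)<v(P')\quad\text{whenever }P\in\operatorname{supp}u\cap\{t\le3r\}\text{ and }P'\in(P+E)\cap\overline Q.\tag{3.1}
$$

Let $t_0$ be the first time at which $A$ meets $\{v=0\}$, with $t_0=\infty$ if there is none. By (3.1), $t_0>2r$.

**Lemma 3.4.** *We have $(1+\eta)Z\le v$ for all finite $t$ with $r\le t\le t_0$.*

*Proof.* Fix $k\in E$. The open set $\{u(\cdot-k)>0\}\cap\{r<t<t_0\}$ lies in $A$, so $v>0$ there. Hence $(1+\eta)u(\cdot-k)-v$ is caloric in this set. It is nonpositive where $u(\cdot-k)=0$, and also at $t=r$ by (3.1). The maximum principle and continuity finish the proof. ∎

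### 3.3. Finite speed at the contact point

Suppose that $t_0<\infty$, and fix $P'=(x',t_0)\in A$ with $v(P')=0$. Call $P$ a *dual point* if $P\in\operatorname{supp}u\cap(P'+E)$. Dual points exist, and they lie in $Q$.

**Lemma 3.5.** *The function $u$ vanishes on $P'+E$. For every dual point $P$, the vector $P'-P=(\xi,\sigma)$ lies on $\partial E$ and has $\xi\ne0$.*

*Proof.* By the definition of $t_0$, we have $v>0$ on $(P+E)\cap\{r\le t<t_0\}$ for each dual point $P$.

**Step 1.** Suppose that $P'-P$ is an interior point of $E$ or the top pole $(0,r)$. We claim that for small $s_0$, the set $P+E$ contains
$$\{(x'+y,\,t_0-s):\ 0<s\le s_0,\ |y|^2\le16ns\}.$$
This is clear for an interior point. At the pole, the required inequality is $|y|^3\le s(2r-s)$, which holds for small $s$.

Lemma B.1 now gives $v(x',t_0-s)\ge cs^{1/4}$. This contradicts (2.1), because $v(P')=0$. In particular, $P'+\operatorname{int}E$ contains no dual point, so $u=0$ on $P'+E$.

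**Step 2.** Suppose that $P'-P=(0,-r)$. Then $P$ is the top pole of $P'+E$. For $\rho^2<r$, the part of $Q_\rho(P)$ outside $P'+E$ lies in a time interval of length at most $\rho^3/r$. Hence $|\{u>0\}\cap Q_\rho(P)|\le C\rho^{n+3}/r$. This contradicts Lemma 3.2 for small $\rho$. ∎

### 3.4. Proof of Theorem 3.1

Suppose that $t_0<\infty$. Take $P'$, $P$ and $(\xi,\sigma)$ as in Lemma 3.5, and let $\nu=-\xi/|\xi|$. For $f(x,t)=|x|^3+t^2$, Taylor's formula gives
$$f\big(\xi+\rho a\nu-\rho y,\ \sigma-\rho^2s\big)=r^2-3|\xi|^2\rho\,(a-y\cdot\nu)+O(\rho^2).$$
Recall that $E=-E$. It follows that, on compact subsets of $\{(y,s,a):a>y\cdot\nu\}$ and for small $\rho$,

$$
P+(\rho y,\rho^2s)\in(x'+\rho a\nu,\,t_0)+E.\tag{3.2}
$$

With $a=0$, (3.2) and Lemma 3.5 give hypothesis 1 of Lemma 3.3. With $a>(y\cdot\nu)^+$, (3.2) and Lemma 3.4 give
$$(1+\eta)u_\rho(y,s)\le\rho^{-1}v(x'+\rho a\nu,t_0)\le a+o(1).$$
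The last inequality follows from $v(P')=0$ and (S4). So hypothesis 2 holds with $\alpha=(1+\eta)^{-1}<1$, which contradicts Lemma 3.3.

Thus $t_0=\infty$. For $t\ge r$ we have $v>0$ on $\operatorname{supp}u$ and $v\ge(1+\eta)u$. Together with (3.1), this proves $u\prec v$. ∎

## 4. Existence and stability

Given a datum $u_0$ and $\lambda>0$, put

$$
g_\lambda(x)=u_0(x)+\big(\lambda-\operatorname{dist}(x,\operatorname{supp}u_0)\big)^+.\tag{4.1}
$$

Then $u_0\prec g_\lambda\prec g_{\lambda'}$ for $\lambda<\lambda'$, and $g_\lambda\Rightarrow u_0$ as $\lambda\to0$.

**Theorem 4.1.** *For every datum $u_0$ there is a weak solution $\overline u$ with $\overline u(\cdot,0)=u_0$. Every subsolution with datum $u_0$ lies below $\overline u$. For every $\beta$, the function $\overline u$ is a singular limit.*

*Proof.* **Step 1. Construction.** Fix $\beta$. By Proposition 2.5, there is a limit $v_k$ of solutions of (1.2) with the fixed datum $g_{1/k}$. The $v_k$ are relaxed solutions, and they satisfy (2.2) with a common $L$.

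By Theorem 3.1 they decrease. By (2.1) they converge locally uniformly to a function $\overline u$. A diagonal argument shows that $\overline u$ is a singular limit with datum $u_0$, and hence a relaxed solution.

Theorem 3.1 gives $w\prec v_k$ for every subsolution $w$ with datum $u_0$. Therefore $\overline u$ is the largest such subsolution, and in particular it does not depend on $\beta$. Taking $w=\overline u$, we also obtain

$$
v_k>0\quad\text{on }\operatorname{supp}\overline u.\tag{4.2}
$$

**Step 2. The heat flux.** Let $\chi=\chi_{\overline u}$ and $0\le\phi\in C_c^\infty(Q)$. By (4.2), $v_k$ is smooth and caloric in a neighborhood of $Q\cap\operatorname{supp}\overline u$. Hence

$$
\iint\chi\,\big(Dv_k\cdot D\phi+\phi\,\partial_tv_k\big)=\iint\chi\operatorname{div}(\phi\,Dv_k)=-\int\phi\,Dv_k\cdot dD\chi.\tag{4.3}
$$

By (2.2), $Dv_k$ and $\partial_tv_k$ converge weakly in $L^2_{\rm loc}(Q)$ to $D\overline u$ and $\overline u_t$. These limits vanish a.e. where $\chi=0$. So the left-hand side of (4.3) tends to $-\int\phi\,d\mu_{\overline u}$.

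The measure $D\chi$ is supported in $\partial\{\overline u>0\}$. On this set $v_k\to0$ locally uniformly, so (2.2) gives $|Dv_k|\le1+o(1)$ there, uniformly on $\operatorname{supp}\phi$. We conclude that
$$\int\phi\,d\mu_{\overline u}\le\int\phi\,d|D\chi| .$$
The opposite inequality is (S1). ∎

Step 2 resembles the way a one-sided foliation prevents loss of area in mean convex mean curvature flow; compare [MS]. Here no monotonicity in time is required.

**Corollary 4.2.** *Let $u_0\prec u_0^j$ and $u_0^j\Rightarrow u_0$. If $w_j$ is a relaxed solution with datum $u_0^j$, then $w_j\to\overline u$ locally uniformly.*

*Proof.* For fixed $k$ and large $j$ we have $u_0^j\prec g_{1/k}$. Theorem 3.1 then gives $\overline u\le w_j\le v_k$. ∎

## 5. Uniqueness properties

The counting argument below is familiar from level set flows. See [FY] for its use in stationary free boundary problems.

**Theorem 5.1.** *Let $u_0^\lambda$ be data indexed by an interval, with $u_0^\lambda\prec u_0^{\lambda'}$ for $\lambda<\lambda'$. For all but countably many $\lambda$, the following hold.*

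1. *There is exactly one relaxed solution with datum $u_0^\lambda$, and it is a weak solution.*
2. *For every $\beta$ and every choice of data $u_{0,\varepsilon}\Rightarrow u_0^\lambda$, the solutions of (1.2) converge to it locally uniformly as $\varepsilon\to0$.*

*Proof.* Suppose that $u_0^\lambda$ admits two different relaxed solutions. Then there are a rational point $P\in Q$ and a rational number $q$ that lies strictly between their values at $P$. By Theorem 3.1, every relaxed solution with parameter $\lambda'>\lambda$ exceeds $q$ at $P$. So the pair $(P,q)$ cannot serve two parameters, and such $\lambda$ form a countable set.

For any other $\lambda$, the only relaxed solution is the one given by Theorem 4.1. By Proposition 2.5, every sequence $\varepsilon_j\to0$ has a subsequence along which the solutions of (1.2) converge to it. ∎

For any datum $u_0$, the theorem applies to the families (4.1) and $(u_0+\lambda)^+$, $\lambda<0$. Thus $u_0$ is a limit, both from above and from below, of data for which the solution is unique.

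## 6. Approximation by semilinear problems

In this section data may change sign. Let $\varepsilon_j\to0$ and $u_0^j\Rightarrow u_0$, with Lipschitz constants at most $L$. Let $u^j$ solve (1.2), and put
$$\beta^j=\beta_{\varepsilon_j}(u^j),\qquad\chi^j=b(u^j/\varepsilon_j),\qquad e^j=|Du^j|^2+\chi^j .$$
Multiplying (1.2) by $u^j_t$ and by $Du^j$ gives the distributional identities

$$
\partial_te^j=2\operatorname{div}(u^j_tDu^j)-2(u^j_t)^2,\qquad D\chi^j=\operatorname{div}T(Du^j)-2u^j_tDu^j.\tag{6.1}
$$

### 6.1. Compactness

The following lemma is essentially contained in [CV1, CLW1, W]. We include its short proof.

**Lemma 6.1.** *Along a subsequence, the following hold.*

1. *$u^j\to u$ locally uniformly on $\overline Q$. The limit is bounded, is caloric in $Q\cap\{u\ne0\}$, and satisfies $|Du|^2\le1+L^2$ and $\mu_u\ge0$.*
2. *$Du^j\to Du$ and $u^j_t\rightharpoonup u_t$ in $L^2_{\rm loc}(Q)$, and $\|u_t\|_{L^2(Q')}\le C(L,Q')$ for $Q'\Subset Q$.*
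3. *$\chi^j\to\chi$ in $L^1_{\rm loc}(Q)$, where $\chi\in\{0,1\}$ a.e. and $D\chi$ is a Radon measure. Moreover, $\chi=1$ on $\{u>0\}$ and $\chi=0$ on $\{u<0\}$.*
4. *$\chi$ has bounded support on bounded time intervals, and it vanishes near $(x_0,0)$ whenever $x_0\notin\operatorname{supp}u_0$.*
5. *With $e=|Du|^2+\chi$,*

$$
\partial_te\le2\operatorname{div}(u_tDu)-2u_t^2,\qquad D\chi=\operatorname{div}T(Du)-2u_tDu,\qquad(\Delta-\partial_t)u^2=2|Du|^2.\tag{6.2}
$$

*Proof.* Statement 1 follows from the maximum principle and Lemmas A.1 and A.2. Testing (1.2) with a cutoff shows that $\beta^j$ is bounded in $L^1_{\rm loc}(Q)$.

For $\phi\in C_c^\infty(Q)$, the first identity in (6.1) gives
$$\iint(u^j_t)^2\phi^2\le\iint\big(e^j|\partial_t\phi^2|+4|Du^j|^2|D\phi|^2\big).$$
Hence $\Delta u^j$ is also bounded in $L^1_{\rm loc}$, and
$$\iint\phi\,Du^j\cdot D(u^j-u)=-\iint(u^j-u)\big(\phi\Delta u^j+D\phi\cdot Du^j\big)\to0 .$$
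This proves statement 2.

We have $|D\chi^j|\le C\beta^j$. So spatial mollification at scale $h$ changes $\chi^j$ by $O(h)$ in $L^1_{\rm loc}$, uniformly in $j$. For fixed $h$, the mollified $e^j$ are bounded in $W^{1,1}_{\rm loc}(Q)$ by (6.1). Since $|Du^j|^2$ converges in $L^1_{\rm loc}$, the sequence $\chi^j$ is precompact.

On $\{\delta\le\chi^j\le1-\delta\}$ we have $\beta^j\ge c_\delta/\varepsilon_j$. This set therefore has local measure $O(\varepsilon_j)$, and statement 3 follows. Statement 4 follows from Lemma B.2.

Finally, we pass to the limit in (6.1), and in
$$(\Delta-\partial_t)(u^j)^2=2|Du^j|^2+2u^j\beta^j,$$
where $0\le u^j\beta^j\le\varepsilon_j\beta^j$. This gives (6.2). ∎

### 6.2. Identification of the positive phase

We combine the monotonicity formula of [W] with a parabolic version of the frequency formula of [VW, KW].

**Lemma 6.2.** *We have $\chi=\chi_u$ a.e. in $Q$.*

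*Proof.* Suppose that $S=\{u=0,\ \chi=1\}$ has positive measure. By the Lebesgue density theorem for parabolic cylinders, there is $P=(x_0,t_0)\in S\cap Q$ with $|Q_\rho(P)\setminus S|=o(\rho^{n+2})$. We may take $x_0=0$.

Write $\tau=t_0-t\in(0,t_0)$, $G=G(x,\tau)$ and $Y=x\cdot Du-2\tau u_t$. Define the following functions of $\tau$:
$$H=\int u^2G,\qquad I=\int|Du|^2G,\qquad V=\int(1-\chi)G,\qquad J=I-V=\int eG-1 .$$

**Step 1. Vanishing of infinite order.** The function $|u|$ is subcaloric. The mean value inequality therefore gives
$$\sup_{Q_{\rho/2}(P)}|u|\le o(1)\sup_{Q_\rho(P)}|u|.$$
Iterating, we get $\sup_{Q_\rho(P)}|u|=O(\rho^m)$ for every $m$. Since $u$ is bounded, this and the choice of $P$ give

$$
H(\tau)=O(\tau^m)\ \text{ for every }m,\qquad \frac1\tau\int_\tau^{2\tau}V\to0\quad\text{as }\tau\to0.\tag{6.3}
$$

**Step 2. Monotonicity.** Test the two identities in (6.1) with $G$ and $DG$, respectively. Using $DG=-\frac{x}{2\tau}G$ and $D^2G=\big(\frac{x\otimes x}{4\tau^2}-\frac{\mathrm{Id}}{2\tau}\big)G$, we find
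$$\frac d{d\tau}\int e^jG=\frac1{2\tau^2}\int\big(x\cdot Du^j-2\tau u^j_t\big)^2G-\frac1\tau\int|Du^j|^2G .$$
By Lemma 6.1 and lower semicontinuity, in the sense of distributions,

$$
J'\ge\frac1{2\tau^2}\int Y^2G-\frac I\tau.\tag{6.4}
$$

The last identity in (6.2) gives $H'=2I$. Differentiating $H$ after the substitution $x=\sqrt\tau\,y$ gives $\tau H'=\int uYG$. Thus

$$
\int uYG=2\tau I.\tag{6.5}
$$

For $W=J-H/(2\tau)$, (6.4) and (6.5) yield
$$W'\ge\frac1{2\tau^2}\int(Y-u)^2G\ge0.$$
Since $W\ge-V-H/(2\tau)$, it follows from (6.3) that $W\ge0$.

If $H\equiv0$, then $I\equiv0$, and so $V\equiv0$. This is impossible, because $\chi$ has bounded support. As $H$ is nondecreasing, the set $\{H>0\}$ is therefore an interval $(\tau_*,t_0)$.

**Step 3. Frequency.** On this interval put
$$N=\frac{2\tau J}H,\qquad M=\frac{2\tau I}H=\frac{\tau H'}H.$$
Since $V\ge0$ and $W\ge0$, we have $M\ge N\ge1$. By (6.5) and the Cauchy–Schwarz inequality, $\int Y^2G\ge4\tau^2I^2/H$. Hence (6.4) implies
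$$\tau N'\ge N+M^2-M-NM=(M-N)(M-1)\ge(M-N)^2 .$$
So $N$ has a nondecreasing representative.

Fix $\tau_0\in(\tau_*,t_0)$ and let $N_0=N(\tau_0)$. Then $\int_{\tau_*}^{\tau_0}(M-N)^2\,d\tau/\tau\le N_0$, and $M\le N_0+1+(M-N)^2$ on $(\tau_*,\tau_0)$. Integrating $\tau H'/H=M$, we obtain
$$H(\tau)\ge e^{-N_0}H(\tau_0)\,(\tau/\tau_0)^{N_0+1}\qquad\text{for }\tau_*<\tau<\tau_0 .$$
By continuity this forces $\tau_*=0$, and then it contradicts (6.3). ∎

### 6.3. Proof of Proposition 2.5

Now let the data be nonnegative. Lemmas 6.1 and 6.2 show that $u$ is admissible and satisfies (S2) and (S3). Lemma A.2 gives the gradient bound in (2.2), and hence (S4). It remains to prove (S1).

Let $\gamma$ be smooth and nondecreasing, with $\gamma=0$ on $(-\infty,1]$ and $\gamma=1$ on $[2,\infty)$. Put
$$\gamma_\delta=\gamma(u/\delta),\qquad m_\delta=\delta^{-1}\gamma'(u/\delta)|Du|^2\ge0.$$
Since $u$ is smooth and caloric in $Q\cap\{u>0\}$,
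$$m_\delta=\operatorname{div}(\gamma_\delta Du)-\gamma_\delta u_t,\qquad m_\delta\,Du=\operatorname{div}\big(\gamma_\delta T(Du)\big)-2\gamma_\delta u_tDu .$$
As $\delta\to0$, these converge in $\mathcal D'(Q)$ to $\mu_u$ and, by (6.2) and Lemma 6.2, to $D\chi_u$. On the support of $m_\delta$ we have $|Du|^2\le1+2L\delta/\sqrt t$. Therefore $|D\chi_u|\le\mu_u$. ∎

### 6.4. The two-phase problem

For data that change sign, the formal limit of (1.2) is the heat equation in both phases, with $|Du^+|^2-|Du^-|^2=1$ on $\partial\{u>0\}$. Here we obtain the separation from a sup-convolution in space, applied before the limit is taken.

**Theorem 6.3.** *For every datum $u_0$ of any sign, there are a singular limit $u$ with datum $u_0$ and bounded Borel functions $q^\pm\ge0$ such that*
$$\Delta u^\pm-\partial_tu^\pm=q^\pm|D\chi_u|\ \text{ in }Q,\qquad(q^+)^2-(q^-)^2=1\quad|D\chi_u|\text{-a.e.}$$

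*Proof.* **Step 1. Separation.** For $\lambda=1,\frac12,\frac13,\dots$, solve (1.2) with the datum $\max_{|h|\le\lambda}u_0(\cdot+h)$. Let $v_\lambda$ be the limits along one common sequence $\varepsilon_j\to0$. The comparison principle for (1.2) and translation invariance give
$$v_\lambda(x,t)\ge v_{\lambda'}(x+h,t)\qquad\text{for }|h|\le\lambda-\lambda'.$$
So $v_\lambda$ decreases to a function $u$, locally uniformly by Lemma A.1. By a diagonal argument, $u$ is a singular limit with datum $u_0$.

Moreover, $v_\lambda(x,t)\ge u(x+h,t)$ for $|h|<\lambda$. For each $t>0$, the function $v_\lambda(\cdot,t)$ is therefore positive on the closure of $\{u(\cdot,t)>0\}$.

**Step 2. The heat flux.** By Lemmas 6.1 and 6.2, the set $\{u(\cdot,t)>0\}$ is bounded and has finite perimeter for a.e. $t$. Apply the Gauss–Green formula on each such slice, as in (4.3), and integrate in time. This gives
$$\Big|\iint\chi_u\big(Dv_\lambda\cdot D\phi+\phi\,\partial_tv_\lambda\big)\Big|\le\sqrt{1+L^2}\int|\phi|\,d|D\chi_u| .$$
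Letting $\lambda\to0$, we get $\mu_{u^+}\le\sqrt{1+L^2}\,|D\chi_u|$. Also $0\le\mu_{u^-}\le\mu_{u^+}$, because $u^-$ is subcaloric and $\mu_u\ge0$. This yields the densities $q^\pm$.

**Step 3. The jump condition.** For a.e. $t$, the equations for $u^\pm$ and the second identity in (6.2) hold on the slice. Fix such a $t$, with $u_t(\cdot,t)\in L^2_{\rm loc}$.

Then $\mathcal H^{n-1}$-a.e. point $x_0\in\partial^*\{u(\cdot,t)>0\}$ is a Lebesgue point of $q^\pm(\cdot,t)$ for the perimeter measure, and satisfies
$$\rho^{1-n}\int_{B_\rho(x_0)}|u_t(x,t)|\,dx\to0.$$
Let $\nu$ be the inner normal at such a point. Let $U$ be a limit of $w_\rho=\rho^{-1}u(x_0+\rho\,\cdot,t)$. By De Giorgi's blow-up theorem [AFP, Theorem 3.59],
$$U^\pm=0\ \text{ on }\{\pm y\cdot\nu\le0\},\qquad\Delta U^\pm=q^\pm(x_0,t)\,\mathcal H^{n-1}\llcorner\nu^\perp .$$
Since $U$ is Lipschitz, reflection and Liouville's theorem give $U=q^+(y\cdot\nu)^+-q^-(y\cdot\nu)^-$.

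The measures $\Delta w_\rho$ are locally bounded, so $Dw_\rho\to DU$ in $L^2_{\rm loc}$, as in Lemma 6.1. The second identity in (6.2) therefore passes to the limit:
$$\nu\,\mathcal H^{n-1}\llcorner\nu^\perp=\operatorname{div}T(DU)=\big((q^+)^2-(q^-)^2\big)\,\nu\,\mathcal H^{n-1}\llcorner\nu^\perp .$$
This is the jump condition. ∎

## Appendix

### A. Parabolic estimates

**Lemma A.1.** *Let $w\in C(\overline Q)$ be $L$-Lipschitz in $x$ and caloric in $Q\setminus\{0\le w\le\varepsilon\}$, where $\varepsilon\ge0$. Then*
$$|w(x,t)-w(x,s)|\le C_nL|t-s|^{1/2}+\varepsilon.$$

*Proof.* Let $s<t$ and $\rho=(t-s)^{1/2}$. Consider a subinterval of $(s,t)$ on which $w(x,\cdot)\notin[-L\rho,\varepsilon+L\rho]$. During this interval, $w$ is caloric in $B_\rho(x)$.

For a standard mollifier $\phi_\rho$ centered at $x$, we then have $|\frac d{dt}\int w\phi_\rho|\le CL/\rho$ and $|\int w\phi_\rho-w(x,\cdot)|\le L\rho$. So $w(x,\cdot)$ oscillates by at most $CL\rho$ on the subinterval.

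Among the values between $w(x,s)$ and $w(x,t)$, those above $\varepsilon+L\rho$ are traversed during one such subinterval. The same is true of those below $-L\rho$. The estimate follows. ∎

The next proof uses the $P$-function method of Modica [M]; see [I] for its parabolic form.

**Lemma A.2.** *Let $u$ solve (1.2) with an $L$-Lipschitz datum $u_0$. Then*
$$|Du|^2\le b(u/\varepsilon)+L^2.$$
*If $u_0\ge0$, then also*
$$|Du|^2\le b(u/\varepsilon)+Lu/\sqrt t.$$

*Proof.* By approximation we may assume that $\beta\ge0$ and $u_0$ are smooth, and that $L>0$. Let $k=k(u,t)>0$ be affine in $u$, with $k_u\ge0$ and $k(u_0,0)\ge L^2$. Put $F=|Du|^2-b(u/\varepsilon)-k$.

We have $F\le0$ at $t=0$, and $Du\to0$ as $|x|\to\infty$. So if $F$ is positive somewhere in a strip $\{t\le t_1\}$, it attains a positive maximum there at a point with $t>0$. At that point $Du\ne0$, and $DF=0$ gives
$$D^2u\,Du=(\beta_\varepsilon+k_u/2)Du.$$
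Hence $|D^2u|\ge\beta_\varepsilon+k_u/2$, and
$$0\le(\partial_t-\Delta)F=-2|D^2u|^2+2\beta_\varepsilon^2+k_u\beta_\varepsilon-k_t\le-\tfrac12k_u^2-k_t .$$

With $k=L^2+\delta t$ this is impossible. Letting $\delta\to0$ proves the first bound.

For the second bound, take $k=L(u+\delta)\theta^{-1/2}$ with $\theta=t+\delta^2/L^2$. The right-hand side above then equals $(k-L^2)/(2\theta)$. It is negative, since $F>0$ and the first bound imply $k<L^2$. Again let $\delta\to0$. ∎

### B. Construction of barriers

**Lemma B.1.** *Let $v$ be continuous and positive on $\{(y,-s):0<s\le s_0,\ |y|^2\le16ns\}$, and caloric in the interior of this set. Then $v(0,-s)\ge cs^{1/4}$ for some $c>0$ and all $s\in(0,s_0]$.*

*Proof.* Put $t=-s$, $q=1-|y|^2/(16ns)$ and $\psi=s^{1/4}q^2$. Then
$$\psi_t-\Delta\psi\le s^{-3/4}q\Big(-\tfrac14q-2(1-q)+\tfrac14\Big)\le0 .$$
The function $\psi$ vanishes on the lateral boundary. Choose $c$ with $c\psi\le v$ at $s=s_0$, and apply the maximum principle. ∎

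**Lemma B.2.** *Let $u^\varepsilon$ solve (1.2), with datum at most $M>0$ everywhere and nonpositive in $B_\rho(x_0)$. Put $\delta=\min(\rho,\rho^2/(4M))$. Then, as $\varepsilon\to0$, $(u^\varepsilon)^+/\varepsilon\to0$ locally uniformly in*
$$\overline Q\cap\{|x-x_0|^2+2nt<\delta^2/2\}.$$

*Proof.* Let $\Phi$ solve $\Phi'=\sqrt{b(\Phi)}$, with $\Phi(s)=s$ for $s\ge1$. Then $\Phi''=\beta(\Phi)$, $\Phi(s)\ge s^+$ and $\Phi(-\infty)=0$. Put
$$\psi=\frac{|x-x_0|^2+2nt}{2\delta}-\frac\delta4,\qquad w=\varepsilon\Phi(\psi/\varepsilon).$$
Since $\psi$ is caloric,
$$w_t-\Delta w+\beta_\varepsilon(w)=\varepsilon^{-1}\Phi''(\psi/\varepsilon)\,(1-|D\psi|^2).$$
Let $\varepsilon\le\delta/4$. Where $\Phi''(\psi/\varepsilon)\ne0$ we have $\psi<\varepsilon$, so $|x-x_0|\le\delta$ and $|D\psi|\le1$. Thus $w$ is a supersolution of (1.2).

At $t=0$ we have $w\ge0$ everywhere, and $w\ge\rho^2/(4\delta)\ge M$ outside $B_\rho(x_0)$. Hence $u^\varepsilon\le w$, and the claim follows. ∎
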